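\documentclass[12pt]{amsproc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\E}{\mathcal E}
\newcommand{\C}{\mathcal C}
\newcommand{\g}{\mathbf g}
\newcommand{\Min}{\operatorname{Min}}

\begin{document}

\title[Marginal subgroups of finite index]{A marginal subgroup of finite index does not force a finite verbal subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} P.~Hall asked whether the verbal subgroup $w(G)$ must be finite when the marginal subgroup $w^*(G)$ has finite index in $G$. For the commutator word this is Schur's theorem. We show that the answer is negative. Every noncyclic finite group occurs as $G/w^*(G)$ for a word $w$ and a finitely generated group $G$ with $w(G)$ infinite cyclic (Theorem \ref{hall}). In particular the index can be $4$, which is the least possible. More generally, we determine which maps from $Q^k$ to a module over a finite group $Q$ are induced by a commutator word on an extension of $Q$ (Theorem \ref{real}).
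\end{abstract}

\maketitle

\section{Introduction}

Let $w=w(x_1,\dots,x_k)$ be a group-word and $G$ a group. The verbal subgroup $w(G)$ is generated by the values of $w$ in $G$. The marginal subgroup $w^*(G)$ consists of the elements $a\in G$ such that
$$w(g_1,\dots,g_ia,\dots,g_k)=w(g_1,\dots,g_i,\dots,g_k)$$
for all $i$ and all $g_1,\dots,g_k\in G$. For $w=[x_1,x_2]$ these subgroups are $G'$ and $Z(G)$, and Schur's theorem says that $G'$ is finite if $G/Z(G)$ is finite. Hall asked whether every word behaves in this way: if $w^*(G)$ has finite index $m$, is $w(G)$ finite, of order dividing a power of $m$? (See \cite[Section 8]{hall}, \cite[Archive, 2.45]{kour} and \cite[Section 1.4]{segal}.) This is so for multilinear commutator words, by a theorem of Baer, and for all words in polycyclic-by-finite groups \cite[Theorems 8.7 and 8.9]{hall}. Finiteness of $w(G)$ is also known for linear groups \cite{merz} and for groups all of whose quotients are residually finite \cite{turner}. Kleiman \cite{kleiman} disproved the assertion about the order, by an example in which $w(G)$ is finite. As far as we know, the question of finiteness has remained open.

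The question is closely related to conciseness. A word $w$ is concise in a class of groups if $w(G)$ is finite for each group $G$ of the class in which $w$ has finitely many values. Ivanov \cite{ivanov} found a word that is not concise in the class of all groups. The hypothesis in Hall's question is stronger: it requires the value of $w$ to depend only on the images of the arguments in a finite quotient. For residually finite groups the two hypotheses are equivalent, since a finite quotient separates the values. So a positive answer would have implied that every word is concise in residually finite groups, which is known only for special families of words (see \cite{dms,as}). Our first result is that the answer is negative.

\begin{theorem}\label{hall} Let $Q$ be a noncyclic finite group. There exist a word $w$ and a finitely generated group $G$ such that $G/w^*(G)\cong Q$ and $w(G)$ is infinite cyclic. Moreover, $w$ takes exactly two values in $G$, and both are central.
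\end{theorem}

If $G/w^*(G)$ is finite and cyclic, then $w(G)$ is finite (Lemma \ref{cyclic}), so the restriction on $Q$ is necessary. For $Q=C_2\times C_2$ one can take
\begin{equation}\label{explicit}
w=[a,a^x,{}_{p-6}\,a,a^x,a^y,a^y]^p,\qquad a=[x,y],
\end{equation}
where $p$ is any sufficiently large prime. Here $[x,y]=x^{-1}y^{-1}xy$, longer commutators are left-normed, and ${}_m\,a$ stands for $m$ consecutive entries equal to $a$.

Theorem \ref{hall} is a consequence of the following result. By a commutator word we mean a word in which each variable has exponent sum zero.

\begin{theorem}\label{real} For every finite group $Q$ and every $k\ge2$ there is a commutator word $w=w(x_1,\dots,x_k)$ with the following property. Let $A$ be a right $\Z Q$-module and $\psi\colon Q^k\to A$ a map whose values generate $A$. Suppose that
\begin{enumerate}
\item[(a)] $\psi(q_1^t,\dots,q_k^t)=\psi(q_1,\dots,q_k)t$ for all $q_1,\dots,q_k,t\in Q$;
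\item[(b)] $\psi(q_1,\dots,q_k)=0$ whenever $\langle q_1,\dots,q_k\rangle$ is cyclic.
\end{enumerate}
Then there exist a finitely generated group $G$ and an epimorphism $G\to Q$, $g\mapsto\bar g$, whose kernel contains $A$, such that $g^{-1}ag=a\bar g$ for $a\in A$, $g\in G$, and
$$w(g_1,\dots,g_k)=\psi(\bar g_1,\dots,\bar g_k)\quad\text{for all } g_1,\dots,g_k\in G.$$
\end{theorem}

Conditions (a) and (b) are clearly necessary for the conclusion to hold with any commutator word. Taking $A$ finite of order coprime to $|Q|$, we see that the phenomenon found by Kleiman also occurs over every noncyclic $Q$. Another consequence concerns Baer invariants, the analogues of the Schur multiplier for arbitrary varieties \cite{lgm}.

\begin{corollary}\label{baer} Let $Q$, $k$ and $w$ be as in Theorem \ref{real}. The Baer invariant of $Q$ with respect to the variety defined by $w$ is free abelian. Its rank is the number of $k$-tuples that generate a noncyclic subgroup of $Q$.
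\end{corollary}

Our groups have infinite Burnside groups as sections, and they leave the problem on conciseness in residually finite groups open. They do show that a positive solution would have to use more than the finiteness of $|G:w^*(G)|$.

The choice of $w$ has a feature in common with the method of Detomi, Morigi and Shumyatsky \cite[Section 3]{dms}. They work in a free group with extensions $v(u_1,\dots,u_r)$ of a multilinear commutator $v$, and pass to abelian sections on which such a word is linear in an entry. Every power of a value is then again a value, and this produces torsion when there are few values. We use the same linearity for the opposite purpose. We take an extension of the lower central word of weight $p-1$ whose entries are conjugate to one another. The entries can then only be rescaled simultaneously, and by Fermat's little theorem this does not change the value modulo $p$. Thus, for suitable arguments, no other nontrivial power of the value is a value (Proposition \ref{rigid}).

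The remaining tools concern free Burnside groups of large exponent. The idea of prescribing the values of independent relators in a central extension is taken from \cite{ao,ivanov,ols}, and that of constructing a word with independent values, to be identified at will afterwards, from \cite{kleiman}. We also need to know that short products of commutators are trivial in the Schur multiplier of a free Burnside group. We deduce this from the work of Delzant--Gromov and Coulon \cite{dg,coulon} and from the projection axioms of \cite{bbfs}.

\section{Preliminaries}

We write $x^y=y^{-1}xy$, and $K^n$ for the subgroup generated by the $n$th powers in a group $K$.

\begin{lemma}\label{cyclic} If $G/w^*(G)$ is cyclic of finite order $m$, then $|w(G)|$ divides $m$.
\end{lemma}
\begin{proof} Let $G=\langle t\rangle w^*(G)$ and let $e$ be the greatest common divisor of the exponent sums of $w$. Then $w(G)=w(\langle t\rangle)=\langle t^e\rangle$. Since $t^m$ is marginal, $\langle t^{me}\rangle=w(\langle t^m\rangle)=1$.
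\end{proof}

The next two lemmas are well known.

\begin{lemma}\label{torsionfree} If $R$ is a normal subgroup of a free group $F$, then $F/R'$ is torsion-free.
\end{lemma}
\begin{proof} Suppose that $x^n\in R'$ with $n\geq1$, and put $H=\langle x,R\rangle$. Since $H/H'$ is torsion-free and $H/R$ is cyclic, $x\in H'\le R$. Since $R/R'$ is torsion-free, $x\in R'$.
\end{proof}

\begin{lemma}\label{magnus} Let $F$ be a free group, $K$ a normal subgroup such that $\Lambda=F/K$ is torsion-free, and $p$ a prime. Regard $V=K/K'K^p$ as an $\Fp\Lambda$-module under conjugation.
\begin{enumerate}
\item If $0\ne v\in V$, then the vectors $v^\lambda$, $\lambda\in\Lambda$, are pairwise non-proportional.
\item If the images of $s,t\in F$ generate a free abelian subgroup of rank two in $\Lambda$, then $[s,t]$ has nonzero image in $V$.
\end{enumerate}
\end{lemma}
\begin{proof} Let $(f_i)$ be a basis of $F$ and $W$ the free right $\Fp\Lambda$-module with basis $(e_i)$. Define $\partial\colon F\to W$ by $\partial f_i=e_i$ and $\partial(gh)=(\partial g)h+\partial h$. This map induces the Magnus embedding of modules $V\to W$, which is the inclusion of the $1$-cycles in the $1$-chains of the Cayley graph of $\Lambda$.

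(1) If $v^\lambda$ is proportional to $v$, then $\lambda$ permutes the finite support of $v$ in $W$. Hence $\lambda$ has finite order and so $\lambda=1$.

(2) Otherwise $0=\partial[s,t]=(\partial s)(t-1)-(\partial t)(s-1)$. Both $W$ and $\Fp\Lambda$ are free over the Laurent polynomial ring $\Fp[s^{\pm1},t^{\pm1}]$, so $\partial s=\xi(s-1)$ for some $\xi\in W$. The module map $\mu\colon W\to\Fp\Lambda$, $e_i\mapsto f_i-1$, satisfies $\mu(\partial g)=g-1$. Thus $s-1=\mu(\xi)(s-1)$ and $\mu(\xi)=1$. This is impossible, because $\mu$ maps into the augmentation ideal.
\end{proof}

We will use two descriptions of free Burnside groups. The first is contained in \cite[\S19 and Theorem 31.1]{ols}; see also \cite{ao}.

\begin{proposition}\label{periods} For all sufficiently large odd $n$ the following holds. Every free group $K$ of finite rank at least two has a subset $\mathcal X$ such that each element of $K$ is conjugate modulo $K^n$ to a power of an element of $\mathcal X$, and the images of the elements $a^n$, $a\in\mathcal X$, form a basis of the free abelian group $K^n/[K^n,K]$.
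\end{proposition}

For an isometry $h$ of a metric space, put $\|h\|=\inf_x d(x,hx)$, and let $\Min(h)$ be the set where the infimum is attained. This set is nonempty if $h$ belongs to a group acting properly and cocompactly on a proper space.

\begin{proposition}\label{tower} There are positive constants $\delta,\tau,\ell,n_1$ and a function $\Delta$ with the following property. Let $K$ be free of finite rank at least two and let $n\ge n_1$ be odd. Then there is a sequence of epimorphisms $K=\Gamma_0\to\Gamma_1\to\cdots$ with direct limit $K/K^n$, where $\Gamma_i$ acts properly and cocompactly by isometries on a proper geodesic $\delta$-hyperbolic space $X_i$, and the following hold.
\begin{enumerate}
\item Every infinite virtually cyclic subgroup of $\Gamma_i$ is cyclic.
\item If $h\in\Gamma_i$ has infinite order, then $d(x,h^mx)\ge\tau|m|$ for all $x\in X_i$ and $m\in\Z$.
\item The kernel of $\Gamma_i\to\Gamma_{i+1}$ is generated by the elements $h^n$, $h\in\mathcal P_i$, where $\mathcal P_i$ is the set of elements of infinite order which are not proper powers and satisfy $\|h\|\le\ell$.
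\item If $h,h'\in\mathcal P_i$ generate a noncyclic subgroup and $D\geq0$, then the $D$-neighbourhoods of $\Min(h)$ and $\Min(h')$ meet in a set of diameter at most $\Delta(D)$.
\end{enumerate}
\end{proposition}

This is the sequence obtained in \cite[Section 7]{coulon} by iterating \cite[Proposition 7.1]{coulon}, starting from a rescaled Cayley tree; see also \cite[Section 10]{cst}. That proposition has two parameters $n_1\le n$, and its lower bound $\tau$ for the injectivity radius depends only on $n_1$. We keep $n_1$ fixed, so none of the constants depends on $n$ or on the rank of $K$. Item (4) is Coulon's bound on the invariant $A(\Gamma_i,X_i)$. It is stated there for neighbourhoods of a fixed radius of the axes of $h$ and $h'$. The axes are uniformly quasi-convex and contain $\Min(h)$ and $\Min(h')$, so a bound for every $D$ follows.

\section{Commutators in free Burnside groups}

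The aim of this section is Proposition \ref{multiplier}. It rests on the following lifting result. The case of genus one is the classical fact that commuting elements of $K/K^n$ lie in a cyclic subgroup, and lifting theorems for other systems of equations are due to Coulon and Sela \cite{cs}. We give a proof since we need a bound which is linear in the genus.

\begin{proposition}\label{lift} There is an absolute constant $\kappa$ with the following property. Let $K$ be free of finite rank at least two, let $\Sigma$ be a closed orientable surface of genus $g\ge1$, and let $n\ge\kappa g$ be odd. Then every homomorphism $\pi_1(\Sigma)\to K/K^n$ lifts to $K$.
\end{proposition}

Fix a term $\Gamma=\Gamma_i$ of the sequence in Proposition \ref{tower} and put $\E=\{\langle h\rangle\mid h\in\mathcal P_i\}$. The group $\Gamma$ is hyperbolic and acts on $\E$ by conjugation. By item (1), each $E\in\E$ is a maximal virtually cyclic subgroup. Hence $E$ is its own normalizer, and distinct members of $\E$ intersect trivially.

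For $E=\langle h\rangle\in\E$ choose an $E$-orbit $O_E\subseteq\Min(h)$, in such a way that $\gamma O_E=O_{\gamma E\gamma^{-1}}$ for $\gamma\in\Gamma$. We give $O_E$ the metric in which $h^ix$ and $h^jx$ are at distance $|i-j|$.

\begin{lemma}\label{proj} There are an absolute constant $\theta>0$ and a $\Gamma$-equivariant family of points $\pi_E(A)\in O_E$, indexed by pairs of distinct $E,A\in\E$, with the following properties. Here $d_E(A,B)$ is the distance from $\pi_E(A)$ to $\pi_E(B)$ in $O_E$.
\begin{enumerate}
\item If $d_E(A,B)>\theta$, then $A\ne B$ and $\pi_A(B)=\pi_A(E)$.
\item For given $A,B$ there are only finitely many $E$ with $d_E(A,B)>\theta$.
\end{enumerate}
\end{lemma}
\begin{proof} For $x\in O_E$ we have $\tau|i-j|\le d(h^ix,h^jx)\le\ell|i-j|$ in $X_i$. So the sets $O_E$ are uniform quasi-geodesics. By Proposition \ref{tower}(4), their nearest point projections to one another have uniformly bounded diameter. By \cite[Proposition 3.1 and Theorem 3.2]{bbf} these projections satisfy the projection axioms, with a constant depending only on $\delta,\tau,\ell,\Delta$.

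Now \cite[Theorem 4.1 and Lemma 4.13]{bbfs} provide an absolute constant $\xi>0$ and an equivariant family of nonempty bounded sets $\pi'_E(A)\subseteq O_E$ with the following property. For distinct $A,B$, the set $\pi'_E(A)\cup\pi'_E(B)$ has diameter greater than $\xi$ in $X_i$ for only finitely many $E$, and for each such $E$ we have $\pi'_A(B)=\pi'_A(E)$. The stabilizer of $E$ acts on $O_E$ by translations, so the sets $O_E$ can be oriented equivariantly. Let $\pi_E(A)$ be the least point of $\pi'_E(A)$ and put $\theta=\xi/\tau$.
\end{proof}

The next lemma is a variant of \cite[Lemma 3.6]{bbfs}. Its use below is modelled on the construction of quasi-cocycles in \cite{ho}.

\begin{lemma}\label{six} Let $A,B,C\in\E$. There are at most six $E\in\E\setminus\{A,B,C\}$ such that $\pi_E(A),\pi_E(B),\pi_E(C)$ are pairwise distinct and two of them are more than $2\theta$ apart.
\end{lemma}
\begin{proof} It suffices to show that at most two such $E$ satisfy $d_E(A,B)>2\theta$. Let $E\neq E'$ be two of them. One of $d_E(A,E')$, $d_E(B,E')$ exceeds $\theta$; suppose it is the first. Lemma \ref{proj} gives $\pi_{E'}(A)=\pi_{E'}(E)$. Hence $d_{E'}(E,B)>2\theta$, and so $\pi_E(B)=\pi_E(E')$.

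If $d_{E'}(A,C)=d_{E'}(E,C)$ were greater than $\theta$, we would get $\pi_E(C)=\pi_E(E')=\pi_E(B)$. If $d_E(B,C)=d_E(E',C)$ were greater than $\theta$, we would get $\pi_{E'}(C)=\pi_{E'}(E)=\pi_{E'}(A)$. Both are excluded, so $d_{E'}(A,C)\le\theta$ and $d_E(B,C)\le\theta$. In the other case the same holds with $A$ and $B$ interchanged. In either case exactly one of $d_E(A,C)$, $d_{E'}(A,C)$ is at most $\theta$. This cannot hold for all pairs among three subgroups.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lift}] Put $\kappa=\max\{n_1,120\theta\}$. Since $\pi_1(\Sigma)$ is finitely presented, the given homomorphism lifts to some term of the sequence $(\Gamma_i)$. So it is enough to lift a homomorphism $\rho\colon\pi_1(\Sigma)\to\Gamma_{i+1}$ to $\Gamma=\Gamma_i$.

Consider the pairs $(P,\tilde\rho)$, where $P\subset\Sigma$ is finite and $\tilde\rho\colon\pi_1(\Sigma\setminus P)\to\Gamma$ is a homomorphism that covers $\rho$ and takes each loop around a puncture into a subgroup $E^n$, $E\in\E$. Such pairs exist: if the images of the standard generators are lifted arbitrarily, the surface relator becomes a product of elements of subgroups $E^n$, and we use one puncture for each factor. Choose a pair with $m=|P|$ minimal. We assume that $m\ge1$ and derive a contradiction.

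Put $\Pi=\pi_1(\Sigma\setminus P)$. Give $\Sigma\setminus P$ a complete hyperbolic metric of finite area and take an ideal triangulation. It has $4g-4+2m$ triangles. Lift it to the hyperbolic plane; from now on vertices, edges and triangles are those of the lift. The group $\Pi$ acts freely on the triangles and on the unoriented edges, and it acts on $\E$ and on the sets $O_E$ through $\tilde\rho$.

The triangles at a vertex $x$ can be listed as $xy_jy_{j+1}$, $j\in\Z$, with vertices in positive cyclic order. Let $\gamma_x$ be the generator of the stabilizer of $x$ that increases the indices, and put $c_x=\tilde\rho(\gamma_x)$. By minimality $c_x\ne1$. So $c_x\in E_x^n$ for a unique $E_x\in\E$, which we call the label of $x$.

We say that $E\in\E$ \emph{crosses} an edge $xy$ if $E\ne E_x,E_y$ and $d_E(E_x,E_y)>2\theta$. An edge \emph{separates} two vertices, or a vertex and the interior of a triangle, if they lie strictly on opposite sides of it. Two distinct vertices are \emph{linked} if they have the same label $E$ and $E$ crosses all edges that separate them.

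\medskip
\emph{Step 1. If $x$ and $y$ are linked, then $c_x=c_y$.}

If $y=\eta x$ with $\eta\in\Pi$, then $\tilde\rho(\eta)$ normalizes $E_x$, so it lies in $E_x$, and $c_y=c_x$. Thus it suffices to show that linked vertices lie over the same puncture. Suppose not, and choose linked vertices $x,y$ over different punctures for which the number $r$ of separating edges is minimal. Let $E$ be their label and $\alpha$ the geodesic from $x$ to $y$. We claim that $\alpha$ is disjoint from $\eta\alpha$ for all $1\ne\eta\in\Pi$.

This is clear if $r=0$, when $\alpha$ is an edge. Otherwise $\alpha$ passes through triangles $T_0,\dots,T_r$, and $E$ crosses the common side $e_i$ of $T_{i-1}$ and $T_i$. Suppose that $\eta\alpha$ meets $\alpha$. The two geodesics are distinct, so they meet transversally. Let $E'$ be the label of $\eta x$ and $\eta y$.

Assume first that $E'=E$. The two geodesics pass through a common triangle $T_i=\eta T_j$, where $i\neq j$. Replacing $\eta$ by $\eta^{-1}$ if necessary, we may assume that $i<j$. Every edge separating $x$ from $\eta y$ is among $e_1,\dots,e_i,\eta e_{j+1},\dots,\eta e_r$. Hence $x$ and $\eta y$ are linked, contrary to the choice of $r$.

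Assume now that $E'\neq E$. Since $E$ crosses $e_i$, this edge has an end $v_i$ with $d_E(E',E_{v_i})>\theta$. By Lemma \ref{proj},
\begin{equation}\label{marked}
E_{v_i}\ne E'\quad\text{and}\quad\pi_{E'}(E_{v_i})=\pi_{E'}(E).
\end{equation}
The same is trivially true for $v_0=x$ and $v_{r+1}=y$. In particular no $v_i$ is an end of $\eta\alpha$. As $x$ and $y$ lie on opposite sides of $\eta\alpha$, so do $v_i$ and $v_{i+1}$ for some $i$. These are vertices of $T_i$, and the edge $v_iv_{i+1}$ separates $\eta x$ from $\eta y$. Therefore $E'$ crosses it, contrary to (\ref{marked}). The claim follows.

So $\alpha$ projects to a simple arc between two different punctures. Let $D\subset\Sigma$ be a small closed disc around this arc. The group $\pi_1(D\setminus P)$ is conjugate to $\langle\gamma_x,\gamma_y\rangle$, which $\tilde\rho$ maps into $E^n$. Restricting $\tilde\rho$ to the complement of $D$ and collapsing $D$ to a point, we obtain a pair with $m-1$ punctures. This contradiction completes Step 1.

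\medskip
\emph{Step 2. Two functions on triangles.}

Call $E$ \emph{active} at a triangle $T$ if there is a vertex $x$ with label $E$ such that $E$ crosses all edges separating $x$ from $T$. In this case we orient $O_E$ so that $c_x$ is a translation in the positive direction, and regard differences of points of $O_E$ as integers. Any two such vertices $x$ are linked, so by Step 1 the orientation depends only on $E$ and $T$. The labels of the vertices of $T$ are active at $T$. If $E$ is active at $T$ and crosses the common side of $T$ and $T'$, then it is active at $T'$, with the same orientation.

Let $T=xyz$, with vertices in positive cyclic order. For $E$ active at $T$ put $t_E(x,y)=\pi_E(E_y)-\pi_E(E_x)$ if $E$ crosses $xy$, and $t_E(x,y)=0$ otherwise. Set
$$\beta(T)=\sum_{E\text{ active at }T}\bigl(t_E(x,y)+t_E(y,z)+t_E(z,x)\bigr).$$
The sum is finite by Lemma \ref{proj}(2), and $\beta$ is $\Pi$-invariant. The contributions of an edge to its two triangles cancel. Hence, if $\mathcal T$ is a set of representatives of the $\Pi$-orbits of triangles,
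\begin{equation}\label{zero}
\sum_{T\in\mathcal T}\beta(T)=0.
\end{equation}

For adjacent vertices $x,y$ define $q(x,y)\in O_{E_x}$ as follows. If $E_x\ne E_y$, put $q(x,y)=\pi_{E_x}(E_y)$. On the remaining edges choose points $q(x,y)=q(y,x)$ in any $\Pi$-equivariant way. For $T=xyz$ as above put
$$\sigma(T)=\bigl(q(x,z)-q(x,y)\bigr)+\bigl(q(y,x)-q(y,z)\bigr)+\bigl(q(z,y)-q(z,x)\bigr).$$
Each bracket belongs to a corner of $T$. If $\gamma_xy_0=y_l$, then the brackets at $x$ of the triangles $xy_jy_{j+1}$, $0\le j<l$, add up to $c_xq(x,y_0)-q(x,y_0)\ge n$. Summing over the punctures, we obtain
\begin{equation}\label{large}
\sum_{T\in\mathcal T}\sigma(T)\ge mn.
\end{equation}

\medskip
\emph{Step 3. For every triangle $T=xyz$ we have $|\sigma(T)-\beta(T)|\le30\theta$.}

If two of the labels coincide, say $E_x=E_y$, then $t_E(x,y)=0$ and $t_E(y,z)=-t_E(z,x)$ for all active $E$, so $\beta(T)=0$. If $E_z\ne E_x$, the third bracket in $\sigma(T)$ vanishes and the first two cancel. If $E_z=E_x$, all six terms cancel in pairs. So $\sigma(T)=0$ as well.

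Suppose that the three labels are distinct. The contribution of $E_x$ to $\beta(T)$ is $t_{E_x}(y,z)$, which differs from the bracket at $x$ by at most $2\theta$. The same holds for $y$ and $z$. Any other active $E$ contributes zero if it crosses no side, or if two of the points $\pi_E(E_x),\pi_E(E_y),\pi_E(E_z)$ coincide. By Lemma \ref{six}, at most six subgroups remain. For each of them the three differences of projections add up to zero, and at most two differences, of absolute value at most $2\theta$, are omitted from $\beta(T)$. Thus $|\sigma(T)-\beta(T)|\le3\cdot2\theta+6\cdot4\theta=30\theta$.

\medskip
Combining Step 3 with (\ref{zero}) and (\ref{large}), we get
$$mn\le30\theta(4g-4+2m)<120\theta gm.$$
This contradicts $n\ge\kappa g$, and the proposition follows.
\end{proof}

\begin{corollary}\label{short} Let $K$ be a free group, $g\geq1$, and let $n\ge\kappa g$ be odd. If an element of $K^n$ is a product of $g$ commutators in $K$, then it lies in $[K^n,K]$.
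\end{corollary}
\begin{proof} Let $x=[a_1,b_1]\cdots[a_g,b_g]\in K^n$. The case of cyclic $K$ is trivial. Retracting onto a free factor that contains all $a_i,b_i$, we may assume that $K$ has finite rank at least two. By Proposition \ref{lift} there are $a_i'\in a_iK^n$ and $b_i'\in b_iK^n$ with $[a_1',b_1']\cdots[a_g',b_g']=1$. Modulo $[K^n,K]$ the subgroup $K^n$ is central, so $[a_i,b_i]\equiv[a_i',b_i']$ and $x\equiv1$.
\end{proof}

Let $K$ be a free group and $p$ a prime. We write $M=K^p/[K^p,K]$ additively. For a commutator $c=[a,b]$, where $a,b\in K$, let $\hat c$ be the image of $c^p$ in $M$. If $c\notin K^p$, the \emph{type} of $c$ is the conjugacy class of the subgroup $\langle cK^p\rangle$ in $K/K^p$. Let $M_\C$ be the subgroup generated by the elements $\hat c$, where $c$ runs over the commutators of type $\C$.

\begin{proposition}\label{multiplier} There is an absolute constant $p_0\geq5$ such that the following hold for every prime $p\ge p_0$, every free group $K$ and all commutators $c,d$ in $K$.
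\begin{enumerate}
\item If $c\in K^p$, then $\hat c=0$. If $c\notin K^p$, then $\hat c$ has infinite order.
\item If $c$ and $d$ are conjugate modulo $K^p$, then $\hat c=\hat d$.
\item The sum of the subgroups $M_\C$ is direct.
\end{enumerate}
\end{proposition}
\begin{proof} We may assume that $K$ is noncyclic. Take $p_0\ge4\kappa^2$ so large that Proposition \ref{periods} applies. Then Corollary \ref{short} applies to products of at most $2\sqrt p$ commutators.

If $K_0$ is a free factor of $K$, a retraction shows that $M_0=K_0^p/[K_0^p,K_0]$ embeds in $M$. The group $M$ is the directed union of the subgroups $M_0$ with $K_0$ noncyclic of finite rank, so it is torsion-free by Proposition \ref{periods}. Let $c_1,\dots,c_s$ be commutators of pairwise different types, contained in such a $K_0$. By the same proposition, $c_i=(a_i^{e_i})^{h_i}r_i$, where the $a_i$ are distinct elements of $\mathcal X$, $p\nmid e_i$, $h_i\in K_0$ and $r_i\in K_0^p$. Thus $\hat c_i$ is congruent modulo $pM_0$ to $e_i$ times the basis element $a_i^p$. It follows that $\hat c_1,\dots,\hat c_s$ are linearly independent over $\Z$. In particular, the second assertion of (1) holds.

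The first assertion of (1) is immediate from Corollary \ref{short}. If $d^{-1}c^h\in K^p$ with $h\in K$, the corollary gives $d\equiv c^h$ modulo $[K^p,K]$. Taking $p$th powers, we obtain (2).

Finally, let $c,d$ have the same type, so that $d\equiv(c^h)^e$ modulo $K^p$ with $p\nmid e$. By the pigeonhole principle there are integers $r,t$ with $0<|r|,|t|<\sqrt p$ and $re\equiv t\pmod p$. The element $d^r(c^h)^{-t}$ lies in $K^p$ and is a product of fewer than $2\sqrt p$ commutators. Hence it lies in $[K^p,K]$, and $r\hat d=t\hat c$. So $M_\C$ is contained in the line of $M\otimes\mathbb Q$ spanned by any $\hat c$ with $c$ of type $\C$. We have seen that these lines are independent, which proves (3).
\end{proof}

\section{Combinatorics of commutators of weight $p-1$}

Throughout this section $F$ is a free group and $K$ is a normal subgroup such that $\Lambda=F/K$ is torsion-free. We fix words $s_1,t_1,\dots,s_l,t_l$ in $x_1,\dots,x_k$, put $a_j=[s_j,t_j]$, and assume that
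\begin{equation}\label{inK}
a_j(\g)\in K\quad\text{for all }\g\in F^k\text{ and }j=1,\dots,l.
\end{equation}
Here and below $F^k$ denotes the set of $k$-tuples $\g=(g_1,\dots,g_k)$. We call an index $j$ \emph{regular} for $\g$ if the images of $s_j(\g)$ and $t_j(\g)$ generate a free abelian subgroup of rank two in $\Lambda$. The set of regular indices depends only on the image of $\g$ in $\Lambda^k$, and it does not change when $\g$ is conjugated by an element of $F$.

Let $p\ge2^{kl+1}+3$ be a prime. For $1\le j\le l$ put
$$m_{ji}=2^{(j-1)k+i-1}\quad(1\le i\le k),\qquad m_{j0}=p-3-\sum_{i=1}^km_{ji}.$$
Thus the numbers $m_{ji}$ with $i\ge1$ are distinct powers of $2$ whose sum is less than $2^{kl}$, while $m_{j0}\ge2^{kl}$. Define
\begin{equation}\label{uj}
u_j=[a_j,\ a_j^{s_j},\ {}_{m_{j0}}\,a_j,\ {}_{m_{j1}}\,a_j^{x_1},\ \dots,\ {}_{m_{jk}}\,a_j^{x_k}].
\end{equation}
In the terminology of \cite{dms}, this is an extension of the lower central word of weight $p-1$. By (\ref{inK}), every value of $u_j$ in $F$ is a commutator of two elements of $K$.

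Let $V=K/K'K^p$, let $S$ be the symmetric algebra of $V$ over $\Fp$, and let $S_{p-2}$ be its homogeneous component of degree $p-2$. The following lemma supplies an abelian section on which commutators of weight $p-1$ are linear in each entry.

\begin{lemma}\label{linear} There exist a group $H$ of exponent dividing $p$, containing $V\otimes S_{p-2}$ as a central subgroup, and a homomorphism $\varphi\colon K\to H$ such that
$$\varphi([b_1,\dots,b_{p-1}])=(v_1\otimes v_2-v_2\otimes v_1)\,v_3\cdots v_{p-1}$$
for all $b_1,\dots,b_{p-1}\in K$, where $v_i$ is the image of $b_i$ in $V$.
\end{lemma}
\begin{proof} Let $\bar S$ be the quotient of $S$ by the terms of degree at least $p-1$. Let $H$ be the set of pairs $(u,\xi)$, where $u\in\bar S$ has constant term $1$ and $\xi\in V\otimes\bar S$, with multiplication $(u,\xi)(u',\xi')=(uu',\xi u'+\xi')$. We have
$$(u,\xi)^p=(u^p,\xi(u-1)^{p-1})=(1,0)$$
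and
$$[(u,\xi),(u',\xi')]=\bigl(1,\ \xi(u'-1)-\xi'(u-1)\bigr).$$
In particular the pairs $(1,\xi)$ with $\xi\in V\otimes S_{p-2}$ are central. Let $\varphi$ take each element of a free basis of $K$, with image $v$ in $V$, to $(1+v,v\otimes1)$. Then $\varphi(b_i)$ equals $(1+v_i,v_i\otimes1)$ up to terms of higher degree in each component. The assertion follows from the commutator formula.
\end{proof}

\begin{proposition}\label{rigid} Suppose that $j$ is regular for $\g\in F^k$. Then $u_j(\g)\notin K^p$. Further, let $1\le j'\le l$ and $\g'\in F^k$ be arbitrary, and suppose that the images of $u_{j'}(\g')$ and $u_j(\g)^e$ are conjugate in $K/K^p$, where $p\nmid e$. Then $j'=j$, the tuples $\g'$ and $\g$ have the same image in $\Lambda^k$, and $e\equiv1\pmod p$.
\end{proposition}
\begin{proof} Let $v$ be the image of $a_j(\g)$ in $V$. Let $\sigma,\lambda_1,\dots,\lambda_k$ be the images of $s_j(\g),g_1,\dots,g_k$ in $\Lambda$, and put $\lambda_0=1$. By Lemma \ref{linear}, $\varphi(u_j(\g))$ equals
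$$\Phi=(v\otimes v^\sigma-v^\sigma\otimes v)f,\qquad\text{where}\quad f=\prod_{i=0}^k(v^{\lambda_i})^{m_{ji}}\in S.$$
Since $j$ is regular, $\sigma\ne1$, and Lemma \ref{magnus} shows that $v$ and $v^\sigma$ are linearly independent. Hence $\Phi\ne0$ and $u_j(\g)\notin K^p$.

We use primes for the corresponding objects attached to $j'$ and $\g'$. As $\Phi$ is central in $H$, we have $\Phi'=e\Phi\ne0$. So $v'$ and $(v')^{\sigma'}$ are also linearly independent. Applying all linear forms on $V$ to the first tensor factor of $\Phi$, we obtain the span of $vf$ and $v^\sigma f$. The greatest common divisor of these polynomials is $f$. The same applies to $\Phi'$, and therefore $f'$ is a nonzero scalar multiple of $f$.

Write $f=\prod_{\lambda\in\Lambda}(v^\lambda)^{\mu(\lambda)}$, where $\mu(\lambda)$ is the sum of the $m_{ji}$ over all $i$ with $\lambda_i=\lambda$. By Lemma \ref{magnus}(1) this is a factorization into powers of pairwise non-proportional linear polynomials. The only factor of multiplicity at least $2^{kl}$ is $v$. Comparing with $f'$, we get $v'=\alpha v$ for some nonzero $\alpha\in\Fp$, and then $\mu'(\lambda)=\mu(\lambda)$ for all $\lambda$.

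For $\lambda\ne1$, the binary expansion of $\mu(\lambda)$ determines the set of pairs $(j,i)$ with $\lambda_i=\lambda$. Since $\sigma\ne1$, not all $\lambda_i$ are trivial. It follows that $j'=j$ and $\lambda_i'=\lambda_i$ for all $i$. In particular $\sigma'=\sigma$. Thus each of the $p-1$ entries of $u_j(\g')$ has image in $V$ equal to $\alpha$ times that of the corresponding entry of $u_j(\g)$. Hence $\Phi'=\alpha^{p-1}\Phi=\Phi$, and so $e\equiv1\pmod p$.
\end{proof}

\section{Proof of Theorem \ref{real}}

Let $J$ be the intersection of the kernels of all homomorphisms from the free group on $x_1,\dots,x_k$ to $Q$. It has finite index, so it has a finite generating set. Let $(s_1,t_1),\dots,(s_l,t_l)$ be all pairs of elements of this set. Choose a prime $p\ge\max\{p_0,2^{kl+1}+3\}$, define $u_j$ by (\ref{uj}), and put
$$w=u_1^p\,u_2^p\cdots u_l^p.$$
This is a commutator word, and it does not depend on $A$ or $\psi$.

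Write $Q=F/R$ with $F$ free of finite rank, and let $K=R'$. The group $\Lambda=F/K$ is torsion-free by Lemma \ref{torsionfree}. All values of $s_j$ and $t_j$ in $F$ lie in $R$, so (\ref{inK}) holds. Thus we are in the situation of Section 4. We write $\bar\g$ for the image of $\g\in F^k$ in $Q^k$.

\begin{lemma}\label{regular} If $\bar\g$ generates a noncyclic subgroup of $Q$, then some index is regular for $\g$.
\end{lemma}
\begin{proof} Let $\Lambda_0$ be the subgroup of $\Lambda$ generated by the image of $\g$. The image of $J$ has finite index in $\Lambda_0$ and lies in the free abelian group $R/R'$. If no index is regular, this image has rank at most one. Then $\Lambda_0$ is torsion-free and virtually cyclic, and therefore cyclic. So is its image in $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}] Let $z_j(\g)$ be the image of $u_j(\g)^p$ in $M=K^p/[K^p,K]$, and let $U$ be the subgroup generated by all $z_j(\g)$. The group $F$ acts on $M$ by conjugation and $z_j(\g)^h=z_j(\g^h)$ for $h\in F$, so $U$ is $F$-invariant. We claim that there is a homomorphism $\omega\colon U\to A$ such that
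\begin{equation}\label{omega}
\omega(z_j(\g))=\begin{cases}\psi(\bar\g)&\text{if $j$ is the least regular index for $\g$,}\\ 0&\text{otherwise.}\end{cases}
\end{equation}

If $u_j(\g)\in K^p$, then $z_j(\g)=0$ by Proposition \ref{multiplier}(1), and $j$ is not regular for $\g$ by Proposition \ref{rigid}. So (\ref{omega}) imposes no condition in this case. For a type $\C$, let $U_\C$ be generated by those $z_j(\g)$ for which $u_j(\g)$ has type $\C$. By Proposition \ref{multiplier}(3), $U$ is the direct sum of the $U_\C$, and it suffices to define $\omega$ on each summand.

If $\C$ is not the type of any $u_j(\g)$ with $j$ regular for $\g$, let $\omega$ vanish on $U_\C$. Otherwise fix such $j$ and $\g$, and let $u_{j'}(\g')$ be any value of type $\C$. Proposition \ref{rigid} shows that $j'=j$, that $\g'$ and $\g$ have the same image in $\Lambda^k$, and that the images of $u_{j'}(\g')$ and $u_j(\g)$ are conjugate in $K/K^p$. By the first two statements, (\ref{omega}) prescribes the same value for $(j',\g')$ as for $(j,\g)$. By the third and Proposition \ref{multiplier}(2), $z_{j'}(\g')=z_j(\g)$. Hence $U_\C$ is generated by the single element $z_j(\g)$, which has infinite order and can be sent to the prescribed value. This proves the claim.

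By (a) we have $\omega(z^h)=\omega(z)\bar h$ for $z\in U$ and $h\in F$, since this holds for the generators. Hence $\ker\omega=L/[K^p,K]$ for a normal subgroup $L$ of $F$, and $L\le K^p\le R$. The image of $w(\g)$ in $M$ is $z_1(\g)+\dots+z_l(\g)$, and
\begin{equation}\label{value}
\omega\bigl(z_1(\g)+\dots+z_l(\g)\bigr)=\psi(\bar\g).
\end{equation}
Indeed, this is clear if some index is regular for $\g$. If none is, both sides vanish by Lemma \ref{regular} and (b). In particular, $\omega$ is surjective.

Put $G=F/L$. This is a finitely generated group mapping onto $Q$ with kernel $R/L$. The map $\omega$ identifies the normal subgroup $U/\ker\omega\le R/L$ with the module $A$. By (\ref{value}), the word $w$ has the required values in $G$.
\end{proof}

\section{Theorem \ref{hall} and Corollary \ref{baer}}

\begin{proof}[Proof of Theorem \ref{hall}] Let $Q=\langle q_1,\dots,q_d\rangle$ and $k=d+1$. Let $A=\Z$ with the trivial action, and let $\psi$ be the characteristic function of the set of conjugates of the tuple $(q_1,\dots,q_d,1)$. Condition (a) is clear, and (b) holds because $Q$ is noncyclic. Take $w$ and $G$ as in Theorem \ref{real}, and let $N$ be the kernel of $G\to Q$.

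The values of $w$ in $G$ are the identity and a generator $z$ of the central subgroup $A$, so $w(G)$ is infinite cyclic. They depend only on the cosets of the arguments modulo $N$, so $N\le w^*(G)$. Conversely, let $a\in w^*(G)$ and choose $g_i\in G$ with $\bar g_i=q_i$. Then
$$w(g_1,\dots,g_d,a)=w(g_1,\dots,g_d,1)=z.$$
Hence $(q_1,\dots,q_d,\bar a)$ is conjugate to $(q_1,\dots,q_d,1)$, and $a\in N$. Thus $G/w^*(G)\cong Q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{baer}] Let $\Omega$ be the set of $k$-tuples generating a noncyclic subgroup of $Q$. Let $A$ be the permutation module with basis $\Omega$, and let $\psi$ be the identity on $\Omega$ and zero elsewhere. Take $G$ as in Theorem \ref{real} and a free group $F$ mapping onto $G$. Let $R$ be the kernel of $F\to Q$; it contains $w(F)$.

By definition, the Baer invariant is $B=(R\cap w(F))/R_0=w(F)/R_0$, where $R_0$ is the least normal subgroup of $F$ modulo which $R$ is marginal. A marginal subgroup centralizes the verbal subgroup, so $B$ is abelian. The image of $w(\g)$ in $B$ depends only on $\bar\g$. It is trivial if $\bar\g\notin\Omega$, because such a tuple can be lifted to a cyclic subgroup of $F$. Thus $B$ is generated by $|\Omega|$ elements. On the other hand, $B$ maps onto $w(G)=A$, which is free abelian of rank $|\Omega|$. Hence $B\cong A$.
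\end{proof}

It remains to justify the example (\ref{explicit}). Apart from the assumptions of Section 4, the proof of Theorem \ref{real} used only the inclusion $K\le R$ and the conclusion of Lemma \ref{regular}. If $Q$ is abelian and $k=2$, all of these hold for $K=F'$, $l=1$ and $(s_1,t_1)=(x,y)$, and the resulting word is (\ref{explicit}). Take $Q=C_2\times C_2$, let $F$ have rank two, and let $\psi\colon Q^2\to\Z$ be the characteristic function of the set of generating pairs. We obtain a two-generator group $G$ in which $w(G)$ is infinite cyclic and $|G:w^*(G)|$ divides $4$. By Lemma \ref{cyclic}, the index is exactly $4$.

\begin{thebibliography}{99}

\bibitem{as} C. Acciarri, P. Shumyatsky, Varieties of groups and the problem on conciseness of words, Ann. Sc. Norm. Super. Pisa Cl. Sci. (2024); arXiv:2308.02209.

\bibitem{ao} I. S. Ashmanov, A. Yu. Ol'shanskii, Abelian and central extensions of aspherical groups, Izv. Vyssh. Uchebn. Zaved. Mat. 1985, no. 11, 48--60.

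\bibitem{bbf} M. Bestvina, K. Bromberg, K. Fujiwara, Proper actions on finite products of quasi-trees, Ann. H. Lebesgue 4 (2021), 685--709; arXiv:1905.10813.

\bibitem{bbfs} M. Bestvina, K. Bromberg, K. Fujiwara, A. Sisto, Acylindrical actions on projection complexes, Enseign. Math. 65 (2019), 1--32; arXiv:1711.08722.

\bibitem{coulon} R. Coulon, On the geometry of Burnside quotients of torsion free hyperbolic groups, Internat. J. Algebra Comput. 24 (2014), 251--345; arXiv:1302.6933.

\bibitem{cs} R. Coulon, Z. Sela, Equations in Burnside groups, arXiv:2112.07409.

\bibitem{cst} R. Coulon, M. Steenbock, Product set growth in Burnside groups, J. \'Ec. polytech. Math. 9 (2022), 463--504; arXiv:2102.10885.

\bibitem{dg} T. Delzant, M. Gromov, Courbure m\'esoscopique et th\'eorie de la toute petite simplification, J. Topol. 1 (2008), 804--836.

\bibitem{dms} E. Detomi, M. Morigi, P. Shumyatsky, Words of Engel type are concise in residually finite groups. Part II, Groups Geom. Dyn. 14 (2020), 991--1005; arXiv:1905.07784.

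\bibitem{hall} P. Hall, The Edmonton notes on nilpotent groups, lectures of 1957; arXiv:2507.09745.

\bibitem{ho} M. Hull, D. Osin, Induced quasicocycles on groups with hyperbolically embedded subgroups, Algebr. Geom. Topol. 13 (2013), 2635--2665.

\bibitem{ivanov} S. V. Ivanov, P. Hall's conjecture on the finiteness of verbal subgroups, Soviet Math. (Iz. VUZ) 33 (1989), no. 6, 59--70.

\bibitem{kour} E. I. Khukhro, V. D. Mazurov (eds.), Unsolved problems in group theory. The Kourovka Notebook, arXiv:1401.0300.

\bibitem{kleiman} Yu. G. Kleiman, Some questions in the theory of varieties of groups, Math. USSR-Izv. 22 (1984), 33--65.

\bibitem{lgm} C. R. Leedham-Green, S. McKay, Baer-invariants, isologism, varietal laws and homology, Acta Math. 137 (1976), 99--150.

\bibitem{merz} Yu. I. Merzlyakov, Verbal and marginal subgroups of linear groups, Dokl. Akad. Nauk SSSR 177 (1967), 1008--1011.

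\bibitem{ols} A. Yu. Ol'shanskii, Geometry of defining relations in groups, Kluwer, Dordrecht, 1991.

\bibitem{segal} D. Segal, Words: notes on verbal width in groups, London Math. Soc. Lecture Note Ser. 361, Cambridge Univ. Press, 2009.

\bibitem{turner} R. F. Turner-Smith, Finiteness conditions for verbal subgroups, J. London Math. Soc. 41 (1966), 166--176.

\end{thebibliography}

\end{document}
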